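\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dup}{\textup{d}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[The Lieb--Solovej conjecture for $\SU(3)$]
{Coherent states, positive vector bundles and \\
the Lieb--Solovej conjecture for $\SU(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

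\begin{abstract}
The Lieb--Solovej conjecture is proved for the group $\SU(3)$:
in every irreducible representation, the integral of any convex function
of the Husimi function is maximized by the coherent states.
Previously this was known for the symmetric powers of $\C^3$ and their duals.
The main ingredient is a pair of matrix inequalities for the logarithmic
derivative of a state, derived from a one-parameter family of
Nakano semipositive metrics on a rank-two bundle over the flag manifold.
As corollaries we obtain the sharp Faber--Krahn, $L^r$ and Wehrl entropy
inequalities for $\SU(3)$.
\end{abstract}

\maketitle

\section{Introduction}

A well-known theorem of Lieb \cite{Lieb78}, conjectured by Wehrl
\cite{Wehrl79}, states that the coherent states of the harmonic oscillator
have the least classical entropy among all quantum states.
Lieb predicted the same for the group $\SU(2)$, and this was
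confirmed $36$ years later by Lieb and Solovej \cite{LS14} in the following
much stronger form. Let $\psi$ be a homogeneous polynomial of degree $a$
on $\C^2$ such that $\abs{\psi}^2$ has mean $1/(a+1)$ with respect to
the uniform probability measure $\dup x$ on the unit sphere. Then
\begin{equation}\label{SU2}
\int_{\abs{x}=1}\Phi\bigl(\abs{\psi(x)}^2\bigr)\,\dup x
\leq\int_0^1\Phi(t^a)\,\dup t
\end{equation}
for every continuous convex function $\Phi$ on $[0,1]$.
Equality holds for $\psi=x_1^a$, and the entropy bound is the case
$\Phi(u)=u\log u$.

Both sides of \eqref{SU2} have a meaning for any irreducible unitary
representation $\pi$ of a compact connected Lie group $K$.
If $\psi_0$ is a highest weight vector of unit length, then the vectors
$\pi(k)\psi_0$ are known as coherent states.
The Lieb--Solovej conjecture for $K$ (see \cite{LS14,LS16} for $K=\SU(N)$)
asserts that
\begin{equation}\label{conj}
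\int_K\Phi\bigl(\abs{\langle\psi,\pi(k)\psi_0\rangle}^2\bigr)\,\dup k
\leq
\int_K\Phi\bigl(\abs{\langle\psi_0,\pi(k)\psi_0\rangle}^2\bigr)\,\dup k
\end{equation}
for all $\pi$, all unit vectors $\psi$ and all continuous convex $\Phi$.

Two kinds of partial results are available.
For arbitrary $K$ and $\pi$, Sugita \cite{Sugita02} established
\eqref{conj} when $\Phi(u)=u^r$ with $r$ a positive integer.
For arbitrary $\Phi$, Lieb and Solovej \cite{LS16} established it for
the symmetric powers of the defining representation of $\SU(N)$, and the
corresponding cases of equality were found by Nicola, Riccardi and Tilli
\cite{NRT24}.
In these representations the coherent states form a projective space.
The inequality \eqref{SU2} has also been derived from the isoperimetric
inequality on the sphere \cite{Frank23,KNOT22}, by a method originating in
\cite{Kulikov22,NT22}.
To our knowledge there is no simple group other than those of rank one
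for which \eqref{conj} has been shown to hold in every irreducible
representation.

In this paper we prove the conjecture for $\SU(3)$.
The irreducible representations of this group are labelled by pairs
$(a,b)$ of nonnegative integers, and those with $ab=0$ are covered by
\cite{LS16}. In all other cases the coherent states are parametrized by
the manifold $X$ of complete flags in $\C^3$. Writing $\mu$ for its invariant
probability measure and $u_{\psi}=\abs{\langle\psi,\pi(k)\psi_0\rangle}^2$
for the Husimi function of a unit vector $\psi$, we show that
\begin{equation}\label{SU3}
\int_X\Phi(u_{\psi})\,\dup\mu\leq
\int_{[0,1]^3}\Phi\bigl(t_1^a\,t_2^b\,t_3^{(a+b)/2}\bigr)\,\dup t.
\end{equation}
For strictly convex $\Phi$ the coherent states are the only cases of equality.
The conjecture for $\SU(N)$ with $N\geq 4$ is not settled here.

Our proof centres on the logarithmic derivative of $\psi$, a meromorphic
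$3\times 3$ matrix $M$ on $X$ with constant eigenvalues $a,0,-b$.
This matrix is neither Hermitian nor bounded. Nevertheless, its averages
with respect to the weights $\varphi(u_{\psi})\geq 0$ turn out to be
Hermitian, and to satisfy
\begin{equation}\label{keyintro}
-b\leq\frac{\int_X\varphi(u_{\psi})M\,\dup\mu}
{\int_X\varphi(u_{\psi})\,\dup\mu}\leq a.
\end{equation}
Given these bounds, \eqref{SU3} follows by a second-variation argument.

\subsection{Outline}
The next section collects the required facts about the representations of
$\SU(3)$ and recalls the H\"ormander--Demailly $L^2$-estimate.
In Section~\ref{secM} we introduce the matrix $M$, state a pair of integral
identities for its entries, and construct two families of semipositive
metrics that match these identities.
Section~\ref{seckey} combines these results to prove \eqref{keyintro}.
In Section~\ref{secmain} we deduce \eqref{SU3}, for mixed as well as pure
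states, and give some applications.

\section{Coherent states and curvature}\label{secprelim}

\subsection{The flag manifold}
Throughout, $x$ is a nonzero column vector and $y$ a nonzero row vector in
$\C^3$, and $^{\ast}$ denotes the conjugate transpose.
The flag manifold is
\[
X=\bigl\{([x],[y])\in\mathbb P^2\times\mathbb P^2:~yx=0\bigr\},
\]
on which $g\in\mathrm{GL}(3,\C)$ acts by $(x,y)\mapsto(gx,yg^{-1})$.
A unitary matrix $k$ with columns $e_1,e_2,e_3$ determines the flag
$(x,y)=(e_1,e_3^{\ast})$. We use this to view functions on $X$ as functions
on $\U(3)$. The measure $\mu$ then becomes normalized Haar measure, and we
omit it from the notation for integrals over $X$.

Local coordinates about the standard flag are given by
\begin{equation}\label{coord}
x=(1,z_1,z_3)^{\mathrm T},\qquad y=(z_1z_2-z_3,-z_2,1).
\end{equation}
By adjunction the canonical bundle of $X$ is $\mathcal O(-2,-2)$, and the
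density of $\mu$ in these coordinates is a constant multiple of
\begin{equation}\label{density}
\abs{x}^{-4}\abs{y}^{-4}
=1-2\abs{z_1}^2-2\abs{z_2}^2-4\abs{z_3}^2+O(\abs{z}^3).
\end{equation}

\subsection{Coherent states}
Fix integers $a,b\geq 1$ and set $d=a+b$.
Let $\HH=\HH_{a,b}$ be the space of polynomials $\psi(x,y)$, homogeneous
of degree $a$ in $x$ and $b$ in $y$, restricted to $yx=0$.
These are the holomorphic sections of $\mathcal O(a,b)$.
By the Borel--Weil theorem $\HH$ is an irreducible representation of
$\SU(3)$ of dimension
\[
D_{a,b}=\tfrac12(a+1)(b+1)(a+b+2),
\]
and every irreducible representation other than the symmetric powers of
$\C^3$ and their duals arises in this way. We put
\[
u_{\psi}=\frac{\abs{\psi(x,y)}^2}{\abs{x}^{2a}\abs{y}^{2b}}
\quad\text{and}\quad
\norm{\psi}^2=D_{a,b}\int_X u_{\psi}.
\]

The sum of $u_{\psi}$ over an orthonormal basis is invariant, and hence equal
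to $1$. Evaluation at a pair of unit vectors $(x,y)$ is therefore represented
by a unit vector of $\HH$. These vectors, up to a phase, are the coherent
states. Thus for $\norm{\psi}=1$ the function $u_{\psi}$ is the Husimi
function of the introduction, and $0\leq u_{\psi}\leq 1$.
The only monomial not vanishing at the standard flag is
\[
\psi_0=x_1^ay_3^b.
\]
It spans a weight space, so that it is the coherent state attached to this
flag. We write $u_0=u_{\psi_0}$.

For $r$ a positive integer $\psi_0^r$ is a coherent state in $\HH_{ra,rb}$.
Hence
\[
\int_X u_0^r=\frac{1}{D_{ra,rb}}=\frac{1}{(1+ra)(1+rb)(1+rd/2)},
\]
and by polynomial approximation
\begin{equation}\label{law}
\int_X\Phi(u_0)=\int_{[0,1]^3}\Phi\bigl(t_1^a\,t_2^b\,t_3^{d/2}\bigr)\,\dup t
\end{equation}
for all continuous $\Phi$.

\subsection{Nakano positivity}
Let $H(z)$ be a smooth, positive definite Hermitian matrix on an open subset of
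$\C^n$. For column vectors $v=(v_1,\dots,v_n)$ the Nakano form of $H$ is
\begin{align}\label{Nakano}
\NN_H(v)&=-\sum_{j,l}v_l^{\ast}H\,\bar\partial_l
\bigl(H^{-1}\partial_jH\bigr)v_j \\
&=\Bigl(\sum_j\partial_jH\,v_j\Bigr)^{\ast}H^{-1}
\Bigl(\sum_j\partial_jH\,v_j\Bigr)
-\sum_{j,l}v_l^{\ast}\bigl(\partial_j\bar\partial_lH\bigr)v_j. \notag
\end{align}
One calls $H$ Nakano semipositive if $\NN_H\geq 0$ everywhere.
This property is preserved by holomorphic changes of frame and by pull-back
under holomorphic maps.

The only nonelementary result that we need is Demailly's form
\cite[Th\'eor\`eme 4.1]{Demailly82} of H\"ormander's $L^2$-estimate
\cite{Hormander65}. We state it for sections of a bundle $E$, regarded as
$(n,0)$-forms with values in $E\otimes K_Y^{-1}$.

\begin{theorem}[H\"ormander--Demailly]\label{thmHD}
Let $Y$ be a compact K\"ahler manifold with a smooth positive volume form
$\nu$, and let $E$ be a Hermitian holomorphic vector bundle on $Y$.
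Locally, write $\rho$ for the density of $\nu$ and $G$ for the Gram matrix of
the metric, and suppose that $H=\rho\, G$ is Nakano semipositive.
Let $F$ be a smooth section of $E$ and $\gamma\geq 0$ a continuous function
such that
\begin{equation}\label{HDhyp}
\Bigl|\sum_l v_l^{\ast}H\,\bar\partial_lF\Bigr|^2\leq\rho\,\gamma\,\NN_H(v)
\end{equation}
at every point and for all $v$.
Then $E$ has a global holomorphic section $F_0$ such that
\[
\int_Y\abs{F-F_0}^2\,\dup\nu\leq\int_Y\gamma\,\dup\nu.
\]
\end{theorem}

\section{The matrix function $M$}\label{secM}

In this section and the next, $\psi\in\HH$ is a fixed unit vector,
$u=u_{\psi}$ and $s=\log u$.

\subsection{Definitions and results}\label{secDR}
A complex $3\times 3$ matrix $Z$ defines an operator on $\HH$ by
\[
(Z\psi)(x,y)=\frac{\dup}{\dup t}\,\psi\bigl(e^{tZ}x,ye^{-tZ}\bigr)\Big|_{t=0}.
\]
This operator is self-adjoint when $Z$ is Hermitian.
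We define the $3\times 3$ matrix $M$ by
\begin{equation}\label{Mdef}
\tr(MZ)=\frac{Z\psi}{\psi}\qquad\text{for all $Z$.}
\end{equation}
Its entries are holomorphic functions on $X\setminus\{\psi=0\}$, and $uM$
extends smoothly to $X$.
The proofs of the following results are deferred to Section~\ref{secproofs}.

\begin{lemma}\label{lemtri}
For $k\in\U(3)$ the matrix $T=k^{-1}M(k)\,k$ is upper triangular with diagonal
$(a,0,-b)$. In particular,
\begin{equation}\label{traces}
Mx=ax,\qquad \tr M=a-b,\qquad \tr M^2=a^2+b^2.
\end{equation}
\end{lemma}

Given a constant row vector $\xi$, set
\begin{equation}\label{fdef}
f=\xi(a-M),\qquad f_j=fe_j,\qquad c_j=\xi e_j.
\end{equation}
Then $f_1=0$ by \eqref{traces}, so that
\begin{equation}\label{split}
\xi(a-M)\xi^{\ast}=f_2\bar c_2+f_3\bar c_3.
\end{equation}
The two terms on the right, like $\abs{f_2}$ and $\abs{f_3}$, depend only on
the flag.

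\begin{lemma}[Integration by parts]\label{lemparts}
Let $g$ be a smooth function on $\R$ that vanishes near $-\infty$. Then
\begin{subequations}
\begin{align}
\int_X g'(s)\abs{f_2}^2&=\int_X(ag'+g)(s)\,f_2\bar c_2 \label{parts2} \\
\intertext{and}
\int_X g'(s)\abs{f_3}^2&=\int_X(dg'+2g)(s)\,f_3\bar c_3
-\int_X g(s)\,f_2\bar c_2. \label{parts3}
\end{align}
\end{subequations}
\end{lemma}

To control the left-hand sides we use a general concavity principle.
Let $Y$, $\nu$ and $\rho$ be as in Theorem~\ref{thmHD}, let $E$ be a
holomorphic vector bundle on $Y$, and let $L$ be a holomorphic line bundle
with a smooth metric, given locally by $e^{-\phi}$.

\begin{definition}\label{defadm}
A smooth family $(h_{\tau})_{\tau\in\R}$ of Hermitian metrics on $E$, with
local Gram matrices $G_{\tau}(z)$, is \emph{admissible} if it is independent
of $\tau$ near $-\infty$ and if
\begin{equation}\label{Hzw}
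H(z,w)=\rho(z)\,G_{w+\bar w-\phi(z)}(z)
\end{equation}
is Nakano semipositive as a function of $(z,w)$, where $w\in\C$.
\end{definition}

A change of trivialization of $L$ shifts $w$ by a holomorphic function of $z$,
so that the definition does not depend on any local choices.

\begin{lemma}[Concavity]\label{lemconc}
Suppose that $(h_{\tau})$ is admissible and that $E$ has no nonzero global
holomorphic sections. Let $\Psi$ be a holomorphic section of $L$, set
$S=\log(\abs{\Psi}^2e^{-\phi})$, and let $f$ be any holomorphic section of $E$
over $\{\Psi\neq 0\}$. Then, with primes denoting derivatives in $\tau$,
\[
\int_Y h''_S(f,f)\,\dup\nu\leq 0.
\]
\end{lemma}

The proof adapts the $L^2$ approach to Pr\'ekopa-type theorems due to
Brascamp and Lieb \cite{BL76} and Berndtsson \cite{Berndtsson98,Berndtsson09};
see also Raufi \cite{Raufi13} for matrix weights.
Note that $f$ may be singular along $\Psi=0$.

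We apply Lemma~\ref{lemconc} twice. In both applications $\chi$ is a smooth
nondecreasing function on $\R$, equal to $0$ near $-\infty$ and to $1$ near
$+\infty$, and for $\kappa>0$
\begin{equation}\label{theta}
\theta_{\kappa}(\tau)=
\exp\Bigl(-\kappa\int_{-\infty}^{\tau}\chi(t)\,\dup t\Bigr).
\end{equation}
All line bundles $L$ carry their standard invariant metrics.

\begin{proposition}\label{propP1}
Let $Y=\mathbb P^1$ with its invariant measure, let $L=\mathcal O(a)$, and let
$E$ be the bundle of row vectors $f\in\C^2$ such that $fx=0$. Then
\[
h_{\tau}(f,f)=\theta_{1/a}(\tau)\abs{f}^2
\]
is admissible.
\end{proposition}

The second application is the main step of the paper. Define
\begin{equation}\label{h23}
h_3=\theta_{2/d}\quad\text{and}\quad
h_2(\tau)=\int_0^{\infty}e^{-t}h_3(\tau-at)\,\dup t,
\end{equation}
so that
\begin{equation}\label{ODE}
ah_2'+h_2=h_3\quad\text{and}\quad dh_3'+2h_3=2(1-\chi)h_3.
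\end{equation}

\begin{proposition}\label{propflag}
Let $Y=X$, $\nu=\mu$ and $L=\mathcal O(a,b)$, and let $E$ be the bundle of
row vectors $f\in\C^3$ such that $fx=0$. Then the family of metrics
\[
h_2(\tau)\abs{fe_2}^2+h_3(\tau)\abs{fe_3}^2
\]
is admissible.
\end{proposition}

The differential equations \eqref{ODE} are dictated by Lemma~\ref{lemparts}.
As we shall see, these same equations turn the Nakano form into a sum of
squares.

\subsection{Proofs of the results of Section~\ref{secDR}}\label{secproofs}

\begin{proof}[Proof of Lemma~\ref{lemtri}]
Take $Z=e_ie_j^{\ast}$ in \eqref{Mdef}. The left-hand side is then $T_{ji}$.
At the point $(x,y)=(e_1,e_3^{\ast})$ we have $Zx=\delta_{j1}e_i$ and
$yZ=\delta_{i3}e_j^{\ast}$. Both vanish if $i<j$, so that $T_{ji}=0$.
If $i=j$, homogeneity gives $T_{ii}=a\delta_{i1}-b\delta_{i3}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemparts}]
For skew-Hermitian $Z$ let $R_Z$ be the vector field
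\[
(R_ZF)(k)=\frac{\dup}{\dup t}F\bigl(ke^{tZ}\bigr)\Big|_{t=0}
\]
on $\U(3)$. Extend this $\C$-linearly in $Z$, and write $R_{ij}$ for the field
corresponding to the matrix unit $E_{ij}$. Then $R_{ij}F$ has integral zero
for all smooth $F$, and
\begin{equation}\label{Rbar}
R_{ij}\bar F=-\overline{R_{ji}F}.
\end{equation}
If $F$ is the restriction of a holomorphic function on an open subset of
$\mathrm{GL}(3,\C)$, the formula defining $R_ZF$ is valid for all complex $Z$.
This applies to $e_j$, $\psi$ and $M$, upon taking $x$ to be the first column
of a matrix and $y$ the last row of its inverse.

Let $i<j$. We have $R_{ij}e_j=e_i$ and $R_{ji}e_i=e_j$.
Right multiplication by $e^{tE_{ij}}$ fixes $x$ and $y$, so that
$R_{ij}\psi=0$ and $R_{ij}M=0$. Furthermore $R_{ji}\psi=T_{ij}\psi$ by
\eqref{Mdef}. Together with \eqref{Rbar} this yields
\[
R_{ij}s=-\bar T_{ij},\qquad R_{ij}f_j=f_i,\qquad R_{ij}\bar c_i=-\bar c_j.
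\]
The function $g(s)f_j\bar c_i$ vanishes near the zeros of $\psi$ and is thus
smooth on $\U(3)$. Applying $R_{ij}$ and integrating gives
\begin{equation}\label{ij}
\int_X g'(s)\,f_j\,\bar c_i\bar T_{ij}
=\int_X g(s)\,(f_i\bar c_i-f_j\bar c_j).
\end{equation}
By Lemma~\ref{lemtri} and \eqref{fdef},
\[
c_1T_{12}=ac_2-f_2\quad\text{and}\quad c_1T_{13}+c_2T_{23}=dc_3-f_3.
\]
Since $f_1=0$, the case $(i,j)=(1,2)$ of \eqref{ij} is \eqref{parts2}, and the
sum of the cases $(1,3)$ and $(2,3)$ is \eqref{parts3}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemconc}]
For $z_0\in\C$ consider
\[
\tilde H(z_0,z)=\rho(z)\,G_{S(z)+z_0+\bar z_0}(z).
\]
Where $\Psi\neq 0$ this is the pull-back of \eqref{Hzw} under the locally
defined holomorphic map $w=z_0+\log\Psi(z)$.
Near a zero of $\Psi$ it coincides with \eqref{Hzw} evaluated at a fixed,
sufficiently negative $w$. Hence $\tilde H$ is smooth and Nakano semipositive.

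Now set $z_0=0$, equip $E$ with the smooth metric $h_S$, and define
\[
F=\tilde H^{-1}(\partial_0\tilde H)f=G_S^{-1}G_S'f.
\]
This vanishes near the zeros of $\Psi$, and is a smooth section of $E$ over
all of $Y$. By \eqref{Nakano},
\[
\NN_{\tilde H}(f,0,\dots,0)=\rho\,\gamma,\qquad\text{where}\quad
\gamma=\abs{F}^2-h_S''(f,f).
\]
In particular $\gamma\geq 0$. Since $f$ is holomorphic, the sesquilinear form
associated with $\NN_{\tilde H}$ takes the value
$-\sum_{l\geq 1}v_l^{\ast}\tilde H\,\bar\partial_lF$ on the pair
$(f,0,\dots,0)$, $(0,v_1,\dots,v_n)$.
The Cauchy--Schwarz inequality for this semipositive form is precisely
\eqref{HDhyp}. We may therefore apply Theorem~\ref{thmHD}, in which $F_0=0$ by
assumption. The result is
\[
\int_Y\abs{F}^2\,\dup\nu\leq\int_Y\bigl(\abs{F}^2-h_S''(f,f)\bigr)\,\dup\nu.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propP1}]
Take $x=(1,z)^{\mathrm T}$, use the frame $(-z,1)$ of $E$, and put
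$\ell=\log(1+\abs{z}^2)$. The density of the invariant measure is proportional
to $e^{-2\ell}$. Up to an additive constant we thus have
\[
-\log H=\ell-\log\theta_{1/a}(w+\bar w-a\ell).
\]
By invariance it suffices to consider $z=0$. There the complex Hessian with
respect to $(z,w)$ is diagonal, with entries $1-\chi\geq 0$ and
$\chi'/a\geq 0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propflag}]
Both $h_2$ and $h_3$ are equal to $1$ near $-\infty$. Introduce
\[
\ep_j=-\frac{h_j'}{h_j},\qquad \eta=\frac{h_3}{h_2},\qquad
\delta=\ep_3-\ep_2,\qquad \beta=2(1-\chi).
\]
The function $h_3$ is nonincreasing and $\ep_3=2\chi/d$ is nondecreasing.
It thus follows from \eqref{h23} that $h_2\geq h_3$ and
$0\leq-h_2'\leq\ep_3h_2$. In other words,
\begin{equation}\label{signs}
0<\eta\leq 1,\qquad 0\leq\ep_2\leq\ep_3\leq 2/d,\qquad
\ep_3'\geq 0,\qquad\beta\geq 0.
\end{equation}
The equations \eqref{ODE} read
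\begin{equation}\label{ODE2}
a\ep_2=1-\eta,\qquad d\ep_3=2-\beta.
\end{equation}
Since $\eta'=-\delta\eta$, they imply that
\begin{equation}\label{ODE3}
a\ep_2'=\delta\eta,\qquad 1+\eta-b\ep_3=\beta+a\delta.
\end{equation}

By $\U(3)$-invariance we need only compute the Nakano form of \eqref{Hzw} at
$z=0$ in the coordinates \eqref{coord}, and at an arbitrary point $w_0$.
Write $w=w_0+z_0$. Below, $\ep_j$, $\eta$, $\delta$ and $\beta$ are evaluated
at $\tau_0=2\Re w_0$, and $H$ is divided by a positive constant so that
$\rho(0)=h_2(\tau_0)=1$.

We trivialize $E$ by $f=(-z_1p-z_3q,\,p,\,q)$ with $(p,q)\in\C^2$.
The cross product of $f$ and $y$ is $(p+z_2q)\,x$, and its length is
$\abs{fe_2}\abs{y}$. Hence, up to terms of third order in $z$,
\begin{align*}
\abs{fe_2}^2&=\abs{p+z_2q}^2+\abs{z_1p}^2-\abs{z_2p}^2, \\
\abs{fe_2}^2+\abs{fe_3}^2&=\abs{p}^2+\abs{q}^2+\abs{z_1p+z_3q}^2.
\end{align*}
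To the same order, $\rho$ is given by \eqref{density} and
\[
\phi=a\log\abs{x}^2+b\log\abs{y}^2=a\abs{z_1}^2+b\abs{z_2}^2+d\abs{z_3}^2.
\]
Finally, with $t=z_0+\bar z_0-\phi$,
\[
h_j(\tau_0+t)=h_j(\tau_0)
\bigl(1-\ep_jt+\tfrac12(\ep_j^2-\ep_j')t^2+O(t^3)\bigr).
\]

We now multiply out the Hermitian form
$\rho\,(h_2\abs{fe_2}^2+h_3\abs{fe_3}^2)$ and sort the result by bidegree in
$(z_0,\dots,z_3)$, abbreviating $p_j=z_jp$ and $q_j=z_jq$.
The constant term is $\abs{p}^2+\eta\abs{q}^2$, the part of bidegree $(1,0)$ is
\[
\bar p\,\bigl((1-\eta)q_2-\ep_2p_0\bigr)-\bar q\,\eta\ep_3q_0,
\]
and the part of bidegree $(1,1)$ is
\begin{align*}
Q&=(\ep_2^2-\ep_2')\abs{p_0}^2+\eta(\ep_3^2-\ep_3')\abs{q_0}^2
-2(\ep_2-\eta\ep_3)\Re(\bar p_0q_2) \\
&\quad+(1-\eta)\bigl(\abs{q_2}^2+\abs{p_1}^2-\abs{p_2}^2\bigr)
+\eta\abs{p_1+q_3}^2 \\
&\quad-(2-a\ep_2)\abs{p_1}^2-(2-b\ep_2)\abs{p_2}^2-(4-d\ep_2)\abs{p_3}^2 \\
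&\quad-\eta(2-a\ep_3)\abs{q_1}^2-\eta(2-b\ep_3)\abs{q_2}^2
-\eta(4-d\ep_3)\abs{q_3}^2.
\end{align*}
Regard $v_j=(p_j,q_j)^{\mathrm T}$ for $0\leq j\leq 3$ as independent vectors.
The second line of \eqref{Nakano} then gives
\begin{align*}
\NN_H(v)&=\abs{(1-\eta)q_2-\ep_2p_0}^2+\eta\ep_3^2\abs{q_0}^2-Q \\
&=\ep_2'\abs{p_0}^2-2\eta\delta\Re(\bar p_0q_2)
+\eta(1+\eta-b\ep_3)\abs{q_2}^2 \\
&\quad+(1+\eta-a\ep_2)\abs{p_1}^2+\eta(4-d\ep_3)\abs{q_3}^2
-\eta\abs{p_1+q_3}^2+P,
\end{align*}
where
\[
P=\eta\ep_3'\abs{q_0}^2+\eta(2-a\ep_3)\abs{q_1}^2
+(3-\eta-b\ep_2)\abs{p_2}^2+(4-d\ep_2)\abs{p_3}^2.
\]
Substituting \eqref{ODE2} and \eqref{ODE3}, we arrive at
\[
\NN_H(v)=\frac{\eta\delta}{a}\abs{p_0-aq_2}^2+\eta\abs{p_1-q_3}^2
+\eta\beta\bigl(\abs{q_2}^2+\abs{q_3}^2\bigr)+P.
\]
By \eqref{signs} every coefficient here and in $P$ is nonnegative.
\end{proof}

\section{An inequality for averages of $M$}\label{seckey}

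We can now prove the bounds \eqref{keyintro}.

\begin{theorem}\label{thmkey}
Let $\varphi\geq 0$ be a continuous function on $[0,1]$ such that
$\varphi(t)=O(t)$ as $t\to 0$. Then $\int_X\varphi(u)M$ is a Hermitian matrix,
and
\[
-b\int_X\varphi(u)\leq\int_X\varphi(u)M\leq a\int_X\varphi(u).
\]
\end{theorem}

\begin{proof}
Fix a row vector $\xi$, and let $f$, $f_j$ and $c_j$ be as in \eqref{fdef}.
Since $fx=0$, the row $f$ is a holomorphic section, over $\{\psi\neq 0\}$, of
the bundle $E$ of Proposition~\ref{propflag}.
A global holomorphic section of $E$ is a constant row vector that annihilates
every $x$, and is therefore zero. Lemma~\ref{lemconc} thus yields
\[
\int_X\bigl(h_2''(s)\abs{f_2}^2+h_3''(s)\abs{f_3}^2\bigr)\leq 0.
\]
We rewrite this using \eqref{parts2} with $g=h_2'$ and \eqref{parts3} with
$g=h_3'$. The coefficient of $f_2\bar c_2$ is $(ah_2'+h_2-h_3)'$, which
vanishes by \eqref{ODE}. We are left with
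\begin{equation}\label{pos3}
\int_X\sigma_3(s)\,f_3\bar c_3\geq 0,\qquad
\sigma_3=-\bigl((1-\chi)\theta_{2/d}\bigr)'.
\end{equation}

Next fix $y$. The flags with this $y$ form the projective line of the plane
$\ker y$, which has orthonormal basis $e_1,e_2$.
On this line $\psi$ is a section of $\mathcal O(a)$, and the restriction of $f$
to $\ker y$ is a section of the bundle of Proposition~\ref{propP1}, of length
$\abs{f_2}$. Again the bundle has no nonzero global holomorphic sections.
Applying Lemma~\ref{lemconc} and then integrating over $y$, we get
\[
\int_X\theta_{1/a}''(s)\abs{f_2}^2\leq 0.
\]
By \eqref{parts2} with $g=\theta_{1/a}'$ this says that
\begin{equation}\label{pos2}
\int_X\sigma_2(s)\,f_2\bar c_2\geq 0,\qquad
\sigma_2=-\bigl((1-\chi)\theta_{1/a}\bigr)'.
\end{equation}

Choose $\chi$ to increase from $0$ to $1$ within the interval
$[0,\varepsilon]$. Then $\sigma_2$ and $\sigma_3$ are probability densities
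supported on this interval. Since $\chi$ may be translated, \eqref{pos3} and
\eqref{pos2} hold for all translates of the $\sigma_j$. They hence hold for the
convolutions $\omega*\sigma_j$, where $\omega\geq 0$ is any continuous function
of compact support. Letting $\varepsilon\to 0$, adding the two inequalities and
using \eqref{split}, we find
\[
\int_X\omega(s)\,\xi(a-M)\xi^{\ast}\geq 0.
\]
Because $uM$ is bounded, dominated convergence allows us to replace
$\omega(s)$ by $\varphi(u)$. The integral is real and nonnegative for every
$\xi\in\C^3$, so that $\int_X\varphi(u)(a-M)$ is Hermitian and positive
semidefinite.

For the lower bound we apply this result to
$\psi(y^{\mathrm T},x^{\mathrm T})\in\HH_{b,a}$.
The map $(x,y)\mapsto(y^{\mathrm T},x^{\mathrm T})$ preserves $\mu$, and the
effect on $M$ is to replace it by $-M^{\mathrm T}$.
\end{proof}

\section{The $\SU(3)$ Lieb--Solovej inequality}\label{secmain}

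We first treat smooth $\Phi$, for which we can identify all local maxima.

\begin{proposition}\label{proplocal}
Let $\Phi$ be smooth on a neighbourhood of $[0,1]$, with $\Phi''>0$ on $[0,1]$.
Then every local maximum of
\[
I(\psi)=\int_X\Phi(u_{\psi})
\]
on the unit sphere of $\HH$ is a coherent state.
\end{proposition}

\begin{proof}
Let $\psi$ be a local maximum and $u=u_{\psi}$.
Given $\zeta\in\HH$ orthogonal to $\psi$, put $g=\zeta/\psi$.
The Husimi function of $(\psi+t\zeta)/\norm{\psi+t\zeta}$ for real $t$ is
\[
u+2tu\Re g+t^2u\bigl(\abs{g}^2-\norm{\zeta}^2\bigr)+O(t^3),
\]
uniformly on $X$. The Hessian of $I$ at the critical point $\psi$ is therefore
\[
B(\zeta)=4\int_X\Phi''(u)u^2(\Re g)^2
+2\int_X\Phi'(u)u\bigl(\abs{g}^2-\norm{\zeta}^2\bigr).
\]
With $\varphi(u)=u^2\Phi''(u)$ it follows that
\begin{equation}\label{diffHess}
B(\zeta)-B(i\zeta)=4\Re\int_X\varphi(u)\,g^2.
\end{equation}

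Define the Hermitian matrix $V$ by $\tr(VZ)=\langle Z\psi,\psi\rangle$, and for
Hermitian $Z$ take
\[
\zeta=Z\psi-\tr(VZ)\,\psi,\qquad\text{so that}\quad g=\tr\bigl((M-V)Z\bigr).
\]
The vector $i\zeta$ is tangent to the curve
$t\mapsto e^{-it\tr(VZ)}\psi(e^{itZ}x,ye^{-itZ})$ on the unit sphere, along
which $I$ is constant. Hence $B(i\zeta)=0$. Since $B(\zeta)\leq 0$, the
right-hand side of \eqref{diffHess} is nonpositive.
Summing over an orthonormal basis of Hermitian matrices $Z$ gives
\[
\Re\int_X\varphi(u)\tr(M-V)^2\leq 0.
\]

Let $A=\int_X\varphi(u)M\big/\int_X\varphi(u)$. This is Hermitian by
Theorem~\ref{thmkey}, and by \eqref{traces} the last inequality may be written
as
\begin{equation}\label{final}
\bigl(a^2+b^2-\tr A^2\bigr)+\tr(A-V)^2\leq 0.
\end{equation}
According to Theorem~\ref{thmkey} and \eqref{traces}, the three eigenvalues of
$A$ lie in $[-b,a]$ and sum to $a-b$. These conditions define a hexagon whose
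vertices are the permutations of $(a,0,-b)$. Thus $\tr A^2\leq a^2+b^2$, with
equality only at the vertices. We conclude from \eqref{final} that $V=A$, and
that this matrix has eigenvalues $a,0,-b$.

After acting on $\psi$ by an element of $\SU(3)$ we may assume that
$\langle E_{11}\psi,\psi\rangle=a$ and $\langle E_{33}\psi,\psi\rangle=-b$.
The self-adjoint operator $E_{jj}$ multiplies a monomial by its degree in $x_j$
minus its degree in $y_j$, so that its spectrum lies in $[-b,a]$.
Consequently $E_{11}\psi=a\psi$ and $E_{33}\psi=-b\psi$, which forces $\psi$ to
be a multiple of $x_1^ay_3^b$.
\end{proof}

The last step is an instance of the characterization of coherent states as the
states of minimal invariant uncertainty, see \cite{DF77}.

A density matrix on $\HH$ is an operator
$\varrho=\sum_j\lambda_j\langle\,\cdot\,,\psi_j\rangle\psi_j$, where the
$\psi_j$ are orthonormal, $\lambda_j>0$ and $\sum_j\lambda_j=1$.
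Its Husimi function is $u_{\varrho}=\sum_j\lambda_ju_{\psi_j}$.
We call $\varrho$ coherent if it is the projection onto a coherent state.

\begin{theorem}[$\SU(3)$ Lieb--Solovej inequality]\label{thmmain}
Let $a,b\geq 1$, let $\varrho$ be a density matrix on $\HH_{a,b}$, and let
$\Phi$ be continuous and convex on $[0,1]$. Then
\[
\int_X\Phi(u_{\varrho})\leq\int_X\Phi(u_0)
=\int_{[0,1]^3}\Phi\bigl(t_1^a\,t_2^b\,t_3^{(a+b)/2}\bigr)\,\dup t.
\]
If $\Phi$ is strictly convex, then equality holds if and only if $\varrho$ is
coherent.
\end{theorem}

\begin{proof}
The evaluation of the right-hand side is \eqref{law}.
Assume first that $u_{\varrho}=u_{\psi}$ for a unit vector $\psi$.
For $\Phi$ as in Proposition~\ref{proplocal}, the functional $I$ attains its
maximum on the unit sphere, and does so exactly at the coherent states.
A general $\Phi$ is the uniform limit of such functions, as may be seen by
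adding $u^2/n$ to its $n$th Bernstein polynomial. This proves the inequality.

In particular, the continuous function
\[
\Delta(t)=\int_X(u_0-t)_+-\int_X(u_{\psi}-t)_+
\]
is nonnegative on $[0,1]$. Every continuous convex $\Phi$ can be written as
\[
\Phi(u)=(1-u)\Phi(0)+u\Phi(1)
-\int_{(0,1)}\bigl(u(1-t)-(u-t)_+\bigr)\,\Phi''(\dup t),
\]
where $\Phi''$ is a positive measure and the integrand is nonnegative.
Since $u_0$ and $u_{\psi}$ have the same mean,
\[
\int_X\Phi(u_0)-\int_X\Phi(u_{\psi})=\int_{(0,1)}\Delta(t)\,\Phi''(\dup t).
\]
Suppose that $\psi$ is not coherent. The left-hand side is then positive for
$\Phi(u)=u^2$, so that $\Delta>0$ on some open interval. For strictly convex
$\Phi$ this interval has positive $\Phi''$-measure, and the inequality is
strict.

For general $\varrho$ we use
$\Phi(u_{\varrho})\leq\sum_j\lambda_j\Phi(u_{\psi_j})$.
If $\Phi$ is strictly convex, equality in the theorem requires that all
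$\psi_j$ are coherent and have the same Husimi function.
They are then proportional, so that there is only one of them.
\end{proof}

Together with the case $ab=0$ of \cite{LS16}, Theorem~\ref{thmmain} establishes
\eqref{conj} for all irreducible representations of $\SU(3)$.

Our first application determines how strongly a state can concentrate on a set
of flags of given measure. It is the $\SU(3)$ analogue of the Faber--Krahn
inequality of Nicola and Tilli \cite{NT22}.

\begin{corollary}[Faber--Krahn inequality]
Let $\Omega\subseteq X$ be measurable, and choose $t\in[0,1]$ such that
$\mu\{u_0>t\}=\mu(\Omega)$. Then for every density matrix $\varrho$
\[
\int_{\Omega}u_{\varrho}\,\dup\mu\leq\int_{\{u_0>t\}}u_0\,\dup\mu.
\]
\end{corollary}

\begin{proof}
Such a $t$ exists by \eqref{law}. The left-hand side is at most
$t\mu(\Omega)+\int_X(u_{\varrho}-t)_+$, and the right-hand side equals
$t\mu(\Omega)+\int_X(u_0-t)_+$.
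\end{proof}

Finally, the choices $\Phi(u)=\pm u^r$ and $\Phi(u)=u\log u$ extend Sugita's
inequalities for $\SU(3)$ to all real exponents, and yield the minimal Wehrl
entropy.

\begin{corollary}
For every density matrix $\varrho$ on $\HH_{a,b}$ and real $r>1$,
\[
\int_X u_{\varrho}^r\leq\frac{2}{(ra+1)(rb+1)(ra+rb+2)},
\]
and the reverse inequality holds for $0<r<1$. Moreover,
\[
-D_{a,b}\int_X u_{\varrho}\log u_{\varrho}\geq
\frac{a}{a+1}+\frac{b}{b+1}+\frac{a+b}{a+b+2}.
\]
In each case equality holds if and only if $\varrho$ is coherent.
\end{corollary}

\end{document}
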